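\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=26mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\loc}{loc}
\newcommand{\one}{\mathbf 1}
\newcommand{\bb}{\mathbf b}

\title{The Conlon--Lee conjecture up to a factor of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a bipartite graph with degrees at most $r$ on one side. Conlon and Lee conjectured that F\"uredi's bound $\ex(n,H)=O(n^{2-1/r})$ can be improved by a power of $n$ unless $H$ contains $K_{r,r}$. For every $r\geq 6$, we obtain such an improvement unless $H$ contains $K_{\lceil r/2\rceil,\lceil r/2\rceil}$.
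\end{abstract}

\section{Introduction}

The extremal number $\ex(n,H)$ is the largest number of edges that an $n$-vertex graph can have without containing $H$. When $H$ is bipartite, even its order of magnitude is usually unknown; see \cite{fs}. Call a bipartite graph with parts $X$ and $Y$ \emph{$r$-bounded} if every vertex of $Y$ has degree at most $r$. The basic estimate for such graphs is due to F\"uredi \cite{furedi}, with a second proof by Alon, Krivelevich and Sudakov \cite{aks}.

\begin{theorem}[F\"uredi, Alon--Krivelevich--Sudakov]\label{faks}
If $H$ is $r$-bounded, then $\ex(n,H)=O(n^{2-1/r})$.
\end{theorem}

The exponent is attained by $K_{r,t}$ for large $t$ \cite{krs}. Conlon and Lee \cite{cl} proposed that a large complete bipartite subgraph is the only possible reason for it to be attained.

\begin{conjecture}[Conlon--Lee]\label{conj}
If $H$ is $r$-bounded and $K_{r,r}$-free, then $\ex(n,H)=O(n^{2-1/r-\varepsilon})$ for some $\varepsilon=\varepsilon(H)>0$.
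\end{conjecture}

For $r=2$ this is a question of Erd\H os about the subdivision of $K_t$. Conlon and Lee answered it, and Janzer \cite{janzer} showed that $\varepsilon=1/(4t-6)$ is admissible. For $r\geq3$, power savings have been published for particular families, such as the $(r-1)$-fold subdivisions of $r$-partite $r$-uniform hypergraphs \cite{st}, hypercubes and bipartite Kneser graphs \cite{js}. Conlon, Janzer and Lee \cite{cjl} proved the weaker bound $o(n^{2-1/r})$ for all $C_4$-free $r$-bounded graphs. Sudakov and Tomon \cite{st} extended this as follows.

\begin{theorem}[Sudakov--Tomon]
If $H$ is $r$-bounded and $K_{r,r}$-free, then $\ex(n,H)=o(n^{2-1/r})$.
\end{theorem}

Their proof uses the hypergraph removal lemma, and does not save a power of $n$. We prove Conjecture \ref{conj} with the size of the forbidden complete bipartite graph halved.

\begin{theorem}\label{half}
Let $r\geq6$. If $H$ is $r$-bounded and $K_{\lceil r/2\rceil,\lceil r/2\rceil}$-free, then $\ex(n,H)=O(n^{2-1/r-\varepsilon})$ for some $\varepsilon=\varepsilon(H)>0$.
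\end{theorem}

Conjecture \ref{conj} itself remains open, and we do not compute $\varepsilon$. Theorem \ref{half} is the case $s=\lfloor r/2\rfloor+1$, $t=\lceil r/2\rceil$ of the next result.

\begin{theorem}\label{unbalanced}
Let $s\geq4$, $t\geq2$ and $s+t\leq r+1$. If $H$ is $r$-bounded and no $s$ vertices of $X$ have $t$ common neighbours, then $\ex(n,H)=O(n^{2-1/r-\varepsilon})$ for some $\varepsilon=\varepsilon(H)>0$.
\end{theorem}

Our most general statement concerns subdivisions. The \emph{subdivision} of a hypergraph with repeated edges is its incidence graph, in which an edge of multiplicity $m$ is represented by $m$ vertices. A subset of an edge $e$ is \emph{private} if the only edges containing it are the copies of $e$.

\begin{theorem}\label{main}
Let $H$ be the subdivision of an $r$-uniform hypergraph in which every edge $e$, of multiplicity $m_e$, has a private subset $S_e$ with $4\leq|S_e|\leq r-m_e$. Then $\ex(n,H)=O(n^{2-1/r-\varepsilon})$ for some $\varepsilon=\varepsilon(H)>0$.
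\end{theorem}

To deduce Theorem \ref{unbalanced}, add leaves to $X$ until all degrees in $Y$ equal $r$. This preserves the hypothesis, and the neighbourhoods of the vertices of $Y$ now form an $r$-uniform hypergraph. Take any $s$ vertices of an edge $e$. They lie in at most $t-1-m_e$ edges $e'$ that are not copies of $e$. Adding one vertex of $e\setminus e'$ for each of these gives a private set of size at most $s+t-1-m_e\leq r-m_e$.

Theorem \ref{main} also applies to partial Steiner systems with repeated edges.

\begin{corollary}
Let $j\geq3$ and $j+m\leq r-1$. Take an $r$-uniform hypergraph whose edges pairwise share at most $j$ vertices, and give each edge multiplicity $m$. Its subdivision $H$ satisfies $\ex(n,H)=O(n^{2-1/r-\varepsilon})$ for some $\varepsilon>0$.
\end{corollary}

As in \cite{cjl,st}, we study the $r$-sets with a common neighbour in the host graph, and we use the distinction between light and heavy sets from \cite{cl,janzer}. We replace the removal lemma by a counting lemma with polynomial error, which compares the host graph with a low rank approximation. Its starting point, Lemma \ref{spectral}, says that an upper bound on the number of copies of $K_{3,4}$ makes the small singular values irrelevant for counting $4$-cycles. Counting lemmas for longer cycles under hypotheses of this kind appear in \cite{cfsz,pascadi}. Our proof combines the densification idea of Conlon, Fox and Zhao \cite{cfz} with the Schur product theorem, used much as in the Krein conditions for strongly regular graphs.

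\section{Proof of Theorem \ref{main}}

We use the following form, due to Jiang and Seiver \cite{jiangseiver}, of a lemma of Erd\H os and Simonovits.

\begin{lemma}
Let $1/2\leq\alpha<1$ and let $N$ be large. Every $N$-vertex graph with at least $N^{1+\alpha}$ edges has a subgraph with $n\geq N^{(\alpha-\alpha^2)/(2+2\alpha)}$ vertices and at least $\frac25n^{1+\alpha}$ edges whose maximum degree is at most $640$ times its minimum degree.
\end{lemma}

Letting $\alpha$ increase to $1-1/r$ and using Theorem \ref{faks}, we see that it is enough to prove the following. Note that $r\geq5$.

\begin{theorem}\label{reduced}
Let $H$ be as in Theorem \ref{main}. There is no sequence of $H$-free graphs $G$, on $n\to\infty$ vertices, in which all degrees are $n^{1-1/r+o(1)}$.
\end{theorem}

\subsection{Conventions}

All objects depend on $n$, which runs through an infinite sequence. We write $\alpha\lesssim\beta$ if $\alpha\leq n^{o(1)}\beta$. We call $\alpha$ \emph{negligible}, and write $\alpha\ll1$, if $|\alpha|\leq n^{-\varepsilon}$ for some fixed $\varepsilon>0$ and all large $n$. The letters $\varepsilon,\delta,\kappa,\tau$ denote positive constants.

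Each lemma concerns all sequences satisfying its hypotheses, and these hypotheses pass to subsequences. Hence, for non-negative quantities, the implications $\alpha\ll1\Rightarrow\beta\ll1$ and $\beta\gtrsim1\Rightarrow\alpha\gtrsim1$ are equivalent. Also, if the hypotheses of a lemma hold uniformly over a family, then so does its conclusion, since we may choose the worst member of the family for each $n$.

A \emph{space} is a finite set with a measure of total mass $\lesssim1$. Points of measure zero are ignored. An integral with no variables displayed is taken over all free variables. A function on $A\times B$ is called a \emph{kernel}, and is also viewed as an operator from $L^2(B)$ to $L^2(A)$. Products involving an adjoint or a projection, such as $\phi\psi^*$ and $\Pi g$, are compositions. All other products and powers are pointwise. We write $\preceq$ for the positive semidefinite order. Three standard facts will be used often.

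\begin{enumerate}[label=(F\arabic*)]
\item If $0\preceq M_i\preceq N_i$ are kernels on $B\times B$, then $0\leq\int\prod_iM_i\leq\int\prod_iN_i$, for any measure on $B$. This follows from the Schur product theorem.
\item If $\|v\|_1\ll1$ and $\|v\|_p\lesssim1$ for a fixed $p>2$, then $\|v\|_2\ll1$.
\item Let $\alpha,\beta_i,\gamma_i$ be boundedly many non-negative functions on a space. Suppose that $\int\alpha\gtrsim1$, $\|\alpha\|_p\lesssim1$ for a fixed $p>1$, $\int\beta_i\lesssim1$ and $\int\gamma_i\ll1$. Then there is a set of measure $\gtrsim1$ on which, uniformly, $\alpha\gtrsim1$, $\beta_i\lesssim1$ and $\gamma_i\ll1$. This follows from the inequalities of H\"older and Markov.
\end{enumerate}

Let $A,B$ be spaces and let $0\leq g\leq n$ be a kernel on $A\times B$. Put $g_b=g(\cdot,b)$. For a tuple $z\in A^j$ put $g_b(z)=\prod_ig_b(z_i)$; we also denote this function of $z$ by $g_b^{\otimes j}$. The two \emph{codegree kernels} are
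\[
\nu=gg^*\ \text{ on }A\times A,\qquad c=g^*g\ \text{ on }B\times B.
\]
Let $\hom_{i,j}(g)=\int\prod_{p\leq i,\,q\leq j}g(x_p,b_q)$ be the weighted count of $K_{i,j}$, with $i$ vertices in $A$. We say that $g$ is \emph{$(i,j)$-tame} if $\hom_{i,j}(g)\lesssim1$. In that case every subgraph of $K_{i,j}$ has weighted count $\lesssim1$. To see this, add to $A$ and to $B$ a point of mass one at which $g$ vanishes. Two applications of H\"older's inequality give $\int\prod g_{pq}(x_p,b_q)\leq\prod\hom_{i,j}(g_{pq})^{1/ij}$, and we take each $g_{pq}$ to be $g$ or $1$. In particular, $\|c\|_i\lesssim1$ and $\|\nu\|_j\lesssim1$ when $i,j\geq2$.

\subsection{Small singular values}

\begin{lemma}\label{spectral}
Let $g$ be $(3,4)$-tame, and let $\phi$ be a kernel with $|\phi|\leq g$ and singular values $\sigma_i$. Then, for every $\kappa>0$,
\[
\sum_{\sigma_i\leq n^{-\kappa}}\sigma_i^4\ll1.
\]
\end{lemma}

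\begin{proof}
Call $\kappa$ bad if the conclusion fails for some choice of $\phi$. No $\kappa\geq2$ is bad, since $\sum\sigma_i^2\lesssim n^2$. So if the lemma is false, there is a bad $\kappa$ such that $1.4\kappa$ is not bad. Put $\sigma=n^{-\kappa}$. Let $\psi$ be the part of the singular value decomposition of $\phi$ with $\sigma_i\leq\sigma$, and put $C=\psi^*\psi$, $D=C^*C$ and $\rho(b)=D(b,b)=\int C(b,b')^2\,db'$. Along a subsequence, $\int\rho\gtrsim1$.

We have $\rho(b)\leq\int(\phi^*\phi)(b,b')^2\,db'\leq\int c(b,b')^2\,db'$, so $\|\rho\|_{3/2}\lesssim1$. By (F3), there is a set $B_0$ on which $\rho\lesssim1$ and for which $\int_{B_0}\rho\gtrsim1$. Define
\[
w(x,b)=\one_{B_0}(b)\int\phi(x,b')C(b',b)\,db'.
\]
Then $\langle\phi,w\rangle=\int_{B_0}\rho$, so Cauchy--Schwarz gives $\langle g,w^2\rangle\gtrsim1$. Write $g=g'+g''$, where $g''$ is the part of $g$ with singular values at most $\sigma^{1.4}$. We show that both parts contribute negligibly to $\langle g,w^2\rangle$, which is a contradiction.

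Since $1.4\kappa$ is not bad, $\|g''g''^*\|_2\ll1$. Now
\[
\langle g'',w^2\rangle=\int\one_{B_0}(b)C(b_1,b)C(b_2,b)\Big(\int g''(x,b)\phi(x,b_1)\phi(x,b_2)\,dx\Big).
\]
By Cauchy--Schwarz in $(b,b_1,b_2)$,
\[
\langle g'',w^2\rangle^2\leq\int_{B_0}\rho^2\cdot\int(g''g''^*)(\phi\phi^*)^2\lesssim\|g''g''^*\|_2\|\nu\|_4^2\ll1.
\]

For the other part, expand $w^4$ as an integral over $b_1,\dots,b_4$ and apply Cauchy--Schwarz in these four variables. This gives $\|w\|_4^4\leq\|\nu\|_4^2\big(\int_{B_0^2}D^4\big)^{1/2}$. We have $0\preceq D\preceq\sigma^2\phi^*\phi$, and $|D|\lesssim1$ on $B_0^2$. So (F1) gives
\[
\int_{B_0^2}D^4\leq\sigma^6\int_{B_0^2}D\cdot(\phi^*\phi)^3\lesssim\sigma^6\|c\|_3^3\lesssim\sigma^6.
\]
Thus $\|w^2\|_2\lesssim\sigma^{1.5}$. As $\|g'\|_2\leq\sigma^{-1.4}\|c\|_2$, we get $|\langle g',w^2\rangle|\lesssim\sigma^{0.1}$.
\end{proof}

\subsection{Restricting to a neighbourhood}

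A \emph{cylinder function} on $A^j$ is a product of $j$ functions with values in $[-1,1]$, the $i$th of which does not depend on the $i$th variable. For $v:A^j\to\mathbb R$, let $\|v\|_\square$ be the maximum of $\langle v,\Phi\rangle$ over cylinder functions $\Phi$, and let
\[
\loc_g(v)=\int\|v\,g_b^{\otimes j}\|_\square\,db.
\]
The next lemma says that a quasirandom function remains quasirandom on a typical neighbourhood. It is important that each extra variable costs only one extra vertex on each side of the complete bipartite graph in the hypothesis.

\begin{lemma}\label{restrict}
Let $j\geq2$.
\begin{enumerate}[label=(\alph*)]
\item If $g$ is $(j+1,j+2)$-tame, $\|v\|_{5/2}\lesssim1$ and $\|v\|_\square\ll1$, then $\loc_g(v)\ll1$.
\item Let $(A_\omega,B_\omega,g_\omega,v_\omega)$ be a family indexed by a space, in which the masses of the $A_\omega$ are uniformly $\lesssim1$. Suppose that the mass of $B_\omega$ and the numbers $\hom_{j,2}(g_\omega)$, $\hom_{j+1,j+2}(g_\omega)$ and $\|v_\omega\|_{5/2}^{5/2}$ all have integral $\lesssim1$ over $\omega$. If $\int\|v_\omega\|_\square\,d\omega\ll1$, then $\int\loc_{g_\omega}(v_\omega)\,d\omega\ll1$.
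\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=\int g_b^{\otimes j}\,db$, so that $\|\mu\|_2^2=\hom_{j,2}(g)$ and $\loc_g(v)\leq\langle|v|,\mu\rangle$. In the setting of (b), H\"older's inequality therefore shows that $\omega\mapsto\loc_{g_\omega}(v_\omega)$ has $L^{10/9}$ norm $\lesssim1$. So (b) follows from (a) by (F3). We prove (a) by induction on $j$.

Let $j=2$. Then $\loc_g(v)=\langle v,\phi\psi^*\rangle$ for some kernels with $|\phi|,|\psi|\leq g$. Let $\phi_1,\psi_1$ be their parts with singular values above $n^{-\kappa}$. Lemma \ref{spectral} and H\"older's inequality for Schatten norms give $\|\phi\psi^*-\phi_1\psi_1^*\|_2\ll1$. The kernel $\phi_1\psi_1^*$ is a combination, with coefficients $\lesssim1$, of $\lesssim n^{8\kappa}$ products $e(x)e'(y)$ of singular vectors. Each such vector satisfies $|e(x)|\leq n^{2\kappa}\|\nu(x,\cdot)\|_2$, so $\|e\|_4\lesssim n^{2\kappa}$. Normalising $e,e'$ in $L^4$ and truncating them at height $\|v\|_\square^{-1/3}$ shows that $|\langle v,e\otimes e'\rangle|\lesssim\|e\|_4\|e'\|_4\|v\|_\square^{1/3}$. Hence $|\langle v,\phi_1\psi_1^*\rangle|\lesssim n^{12\kappa}\|v\|_\square^{1/3}$, which is negligible for small $\kappa$.

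Now let $j\geq3$. We assume that $\loc_g(v)\gtrsim1$ and show that $\|v\|_\square\gtrsim1$. The set $B_1$ of those $b$ with $\|g_b\|_1>K$ has measure $\lesssim1/K$. Its contribution to $\loc_g(v)$ is at most $\|v\|_2(\int_{B_1^2}c^j)^{1/2}\lesssim K^{-1/(j+1)}$. We may therefore assume that $\|g_b\|_1\lesssim1$ for all $b$.

Write the points of $A^j$ as $(x,y)$ with $x\in A^{j-1}$, and put $v_y=v(\cdot,y)$ and $G_b=g_b^{\otimes(j-1)}$. There are cylinder functions $\Phi_{b,y}$ on $A^{j-1}$ such that
\[
u_b=\int g_b(y)\,v_y\,\Phi_{b,y}\,dy
\]
satisfies $\int G_b|u_b|\gtrsim1$. As a function of $x$, the integral $\int G_b|u_b|\,db$ is at most $\int|v|\mu\,dy$, so its $L^{10/9}$ norm is $\lesssim1$. By (F3), we may set $v(x,\cdot)=0$ for some values of $x$, keeping $\int G_b|u_b|\gtrsim1$, so that all the remaining $x$ satisfy
\begin{equation}\label{goodx}
\int|v(x,y)|^{5/2}dy\lesssim1,\quad\int G_b(x)\,db\lesssim1,\quad\int G_b(x)G_{b'}(x)c(b,b')^2\,db\,db'\lesssim1.
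\end{equation}
This does not increase $\|v\|_\square$. For such an $x$, give $B$ the measure $G_b(x)\,db$ and consider the linear map taking $v(x,\cdot)$ to $(u_b(x))_b$. Its norm between the $L^2$ spaces is $\lesssim1$ by the last bound in \eqref{goodx}, and its norm between the $L^\infty$ spaces is at most $\max_b\|g_b\|_1$. By the Riesz--Thorin theorem,
\begin{equation}\label{ubound}
\int G_b(x)|u_b(x)|^{5/2}\,db\lesssim1\quad\text{for every }x.
\end{equation}

Let $D(x,y)=\int g_b(y)G_b(x)\Phi_{b,y}(x)u_b(x)\,db$. Then $\langle v,D\rangle=\int G_bu_b^2\gtrsim1$, so $\|D\|_2\gtrsim1$. Writing $N(b,b')=\|u_bu_{b'}G_bG_{b'}\|_\square$, we have $\|D\|_2^2\leq\int cN$. H\"older's inequality, \eqref{goodx} and \eqref{ubound} give $\int c^{6/5}N\lesssim1$. It follows that $\int N\gtrsim1$. Expanding $u_{b'}$, we obtain
\[
\int g_{b'}(y')\,\|u_bv_{y'}G_bG_{b'}\|_\square\,db'\,db\,dy'\gtrsim1.
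\]
Apply (b) for $j-1$ with $\omega=(b,y')$ and $v_\omega=u_bv_{y'}$. Here $A_\omega$ is $A$ weighted by $g_b$, $B_\omega$ is $B$ weighted by $g(y',\cdot)$, and $g_\omega=g$. The graph counts in the hypothesis are counts of subgraphs of $K_{j+1,j+2}$, and the condition on $v_\omega$ follows from \eqref{goodx} and \eqref{ubound}. We conclude that $\int\|u_bv_{y'}G_b\|_\square\,db\,dy'\gtrsim1$. Expanding $u_b$ gives
\[
\int g_b(y)\,\|v_yv_{y'}G_b\|_\square\,db\,dy\,dy'\gtrsim1.
\]
Apply (b) again, with $\omega=(y,y')$, $v_\omega=v_yv_{y'}$, $A_\omega=A$, and $B$ weighted by $g(y,\cdot)$. This gives $\int\|v_yv_{y'}\|_\square\,dy\,dy'\gtrsim1$.

By \eqref{goodx}, the values of $v_{y'}$ exceeding $K$ in absolute value contribute $\lesssim K^{-3/2}$ to this integral. The other values contribute $\lesssim K\|v\|_\square$, because $v_{y'}$ does not depend on $y$. A suitable choice of $K\lesssim1$ gives $\|v\|_\square\gtrsim1$.
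\end{proof}

\subsection{A counting lemma}

From now on $B$ has $n$ points and carries the uniform probability measure.

\begin{definition}
Let $\ell\geq5$. A kernel $0\leq g\leq n$ on $A\times B$ is an \emph{$\ell$-host} if
\begin{enumerate}[label=(H\arabic*)]
\item $g$ is $(r,\ell)$-tame;
\item $\|g_b\|_1$, $\|c(b,\cdot)\|_2$ and $\|\nu(x,\cdot)\|_2$ are $\lesssim1$, uniformly in $b$ and $x$;
\item there is $\delta\in(0,1/r)$ such that $\int c^r\,\one(n^\kappa<c\leq n^\delta)\ll1$ for every $\kappa>0$.
\end{enumerate}
\end{definition}

Under (H1), the points $b$ with $\|c(b,\cdot)\|_2>K$ and the points $x$ with $\|\nu(x,\cdot)\|_2>K$ form sets of measure $\lesssim K^{-2}$. By \emph{trimming} we mean setting $g$ to zero at these points, for a sufficiently large $K\lesssim1$. Trimming preserves (H3), with $\delta/2$ in place of $\delta$, because $c$ can only decrease and the set where $c>n^\delta$ has measure $\lesssim n^{-r\delta}$.

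Let $g$ be an $\ell$-host. Let $\Pi_\kappa$ be the orthogonal projection of $L^2(A)$ onto the span of the singular vectors of $g$ with singular values above $n^{-\kappa}$, and let $L_\kappa=g^*\Pi_\kappa g$. Then $0\preceq L_\kappa\preceq c$, and
\begin{equation}\label{sup}
\|\Pi_\kappa g\|_\infty\lesssim n^{3\kappa},\qquad\|L_\kappa\|_\infty\lesssim n^{2\kappa},\qquad\|c-L_\kappa\|_2\ll1.
\end{equation}
The first two bounds follow from (H2): if $g=\sum\sigma_ie_i\otimes e_i'$, then $\sum\sigma_i^4e_i(x)^2=\|\nu(x,\cdot)\|_2^2$ and $\sum\sigma_i^4e_i'(b)^2=\|c(b,\cdot)\|_2^2$. The third is Lemma \ref{spectral}.

Fix any $\tau\in(0,\delta/3]$, and write $\Pi=\Pi_\tau$, $L=L_\tau$, $\tilde g=\Pi g$ and $\bar g=g-\tilde g$. Whenever $\Pi_\kappa$ appears we assume that $\kappa\leq\tau$. By (F1), $\int c^{r-2}(c-L)^2\leq\int c^r\lesssim1$. So \eqref{sup} and H\"older's inequality give
\begin{equation}\label{tail}
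\int c^{i}(c-L)^2\ll1\qquad\text{for }0\leq i<r-2.
\end{equation}
For $\Psi:B\to[-1,1]$, define two functions on $A^r$ by
\[
f_\Psi=\int\Psi(b)\,g_b^{\otimes r}\,db,\qquad W_\Psi=\int\Psi(b)\,\tilde g_b^{\otimes r}\,db.
\]
We omit the subscript when $\Psi=1$. Thus $f$ counts the common neighbours of an $r$-tuple, and $W$ is its low rank model. By (H1), $\|f\|_\ell\lesssim1$. A superscript $(i)$ on an operator means that it acts on the $i$th variable.

\begin{lemma}\label{stable}
For all $i$ and $\kappa$, we have $\|(\Pi^{(i)}-\Pi_\kappa^{(i)})f_\Psi\|_2\ll1$ and $\|\Pi^{(i)}f_\Psi-W_\Psi\|_2\ll1$.
\end{lemma}

\begin{proof}
The square of the first norm is at most $\int|M|c^{r-1}$, where $M=L-L_\kappa$. By \eqref{sup}, $\|M\|_2\leq n^{-\varepsilon}$ for some $\varepsilon$, so the region $c\leq n^{\varepsilon/r}$ contributes negligibly. The region $n^{\varepsilon/r}<c\leq n^\delta$ contributes negligibly by Cauchy--Schwarz and (H3), since $\int M^2c^{r-2}\lesssim1$ by (F1). The region $c>n^\delta$ contributes $\lesssim n^{2\tau-\delta}$.

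For the second norm it suffices to show that $\|\Pi^{(i)}(1-\Pi^{(p)})f_\Psi\|_2\ll1$ for $p\neq i$. By the first part, we may replace $\Pi^{(i)}$ by $\Pi_\kappa^{(i)}$. The square of the norm is then at most
\[
\int|L_\kappa|\,|c-L|\,c^{r-2}\lesssim n^{2\kappa}\Big(\int c^{r-4}(c-L)^2\Big)^{1/2},
\]
and \eqref{tail} shows that this is negligible for small $\kappa$.
\end{proof}

For $4\leq s<r$, an \emph{$s$-test} is a function on $A^r$ that is a product of $s$ functions with values in $[-1,1]$, the $i$th of which does not depend on $x_i$. Such a test will describe the constraints placed on an edge, with a private set of size $s$, by all the other edges.

\begin{lemma}\label{count}
Let $g$ be an $\ell$-host and let $T$ be an $s$-test.
\begin{enumerate}[label=(\alph*)]
\item If $\ell\geq s+1$, then $\langle T,f_\Psi-W_\Psi\rangle\ll1$.
\item If $\ell\geq s+2$, then $\langle T,f'-W^2\rangle\ll1$, where $f'=\int\one(c(b,b')\leq n^\delta)\,(g_bg_{b'})^{\otimes r}\,db\,db'$.
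\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) put $h=1$ and $F=f_\Psi$. In case (b) put $h=2$, $F=f'$ and $\Psi=1$. For $\bb\in B^h$, let $g_\bb$ and $\tilde g_\bb$ be the products of the corresponding functions $g_b$ and $\tilde g_b$, and let $d(\bb)=\|g_\bb\|_1$. Thus $d=c$ when $h=2$. Put $W_i=\Pi^{(i)}f_\Psi$, so that
\[
W_i^h=\int\Psi(\bb)\,\tilde g_\bb(x_i)\prod_{p\neq i}g_\bb(x_p)\,d\bb.
\]
By Lemma \ref{stable}, $\|W_i^h-W_\Psi^h\|_1\ll1$. So we may replace $W_\Psi$ by whichever $W_i$ is convenient.

Write $z=(x_{s+1},\dots,x_r)$. Let $\mathcal I$ be a family of proper subsets of $[s]$ that is closed under taking subsets. We show by induction on $|\mathcal I|$ that $\langle T,F-W_\Psi^h\rangle\ll1$ whenever $T=\prod_{J\in\mathcal I}v_J(x_J,z)$ with $|v_J|\leq1$. The family of all proper subsets gives the lemma.

\medskip\noindent\emph{The base case.} Suppose that $T=\prod_{i\leq s}v_i(x_i,z)$. We may assume that $v_1\geq0$, and we use $W_1$. For a kernel $\phi$, let $K_z[\phi]=\int g_b(z)\,\phi_b\otimes\phi_b\,db$. Then
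\[
\int\|K_z[\phi]\|_2^2\,dz=\int c^{r-s}(\phi^*\phi)^2.
\]
This is $\lesssim1$ for $\phi=g,\tilde g$ by (F1), and negligible for $\phi=\bar g$ by \eqref{tail}. Put
\[
\Delta(z,\bb)=\int v_1(x,z)\big(g_\bb(x)-\tilde g_\bb(x)\big)\,dx.
\]
If $h=1$, then $\int g_\bb(z)\Delta^2\,d\bb\leq\|K_z[\bar g]\|_1$. If $h=2$, then $g_\bb-\tilde g_\bb=\bar g_bg_{b'}+\tilde g_b\bar g_{b'}$, so the same integral is at most $2\|K_z[\bar g]\|_2(\|K_z[g]\|_2+\|K_z[\tilde g]\|_2)$. In both cases Cauchy--Schwarz gives $\int g_\bb(z)|\Delta|\ll1$. The tuples $\bb$ with $d(\bb)\leq n^\kappa$ contribute at most $n^{s\kappa}\int g_\bb(z)|\Delta|$ to $\langle T,F-W_1^h\rangle$, which is negligible for small $\kappa$. If $h=1$, there are no other tuples, by (H2).

If $h=2$, the pairs with $c>n^\kappa$ contribute negligibly to $\langle T,F\rangle$ by (H3). Their contribution to $\langle T,W_1^2\rangle$ is at most
\[
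\int g_\bb(z)\,c^{s-1}|M_z|\,\one(c>n^\kappa),\quad\text{where }M_z(b,b')=\int v_1(x,z)\tilde g_b(x)\tilde g_{b'}(x)\,dx.
\]
Since $0\preceq M_z\preceq L\preceq c$, we have $|M_z|\lesssim n^{2\tau}$, and (F1) gives $\int g_\bb(z)c^{s-2}M_z^2\leq\int c^r$. The region $n^\kappa<c\leq n^\delta$ therefore contributes negligibly, by Cauchy--Schwarz and (H3). The region $c>n^\delta$ contributes $\lesssim n^{2\tau-\delta}$.

\medskip\noindent\emph{The inductive step.} Let $I$ be a maximal member of $\mathcal I$, of size $j\geq2$, and choose $i\in[s]\setminus I$. For a function $R$ on $A^r$, write
\[
R^\flat(x_I,z)=\int R\prod_{J\in\mathcal I\setminus\{I\}}v_J\;dx_{[s]\setminus I}.
\]
Let $D=(F-W_i^h)^\flat$ and $D_z=D(\cdot,z)$. It is enough to show that $\|D\|_2\ll1$. The induction hypothesis for $\mathcal I\setminus\{I\}$ gives $\int\|D_z\|_\square\,dz\ll1$.

Put $\Lambda=(\int f^2\,dx_{[s]\setminus I})^{1/2}$, so that $\|\Lambda\|_\ell\lesssim1$. We have $|F|\leq f^h$ and $\int W_i^2\,dx_i\leq\int f^2\,dx_i$, so $|D|\lesssim\Lambda^h$. In particular $\|D\|_{5/2}\lesssim1$. Define
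\[
N_p=\int g_\bb(z)\,d(\bb)^p\,\|D_z\,g_\bb^{\otimes j}\|_\square\,d\bb\,dz.
\]
We claim that $N_0\ll1$. Apply Lemma \ref{restrict}(b) with $\omega=z$, $v_\omega=D_z$, and $B$ weighted by $b\mapsto g_b(z)$. This proves the claim for $h=1$. For $h=2$, apply the lemma once more, with $\omega=(z,b)$ carrying the measure $g_b(z)\,dz\,db$, with $A$ weighted by $g_b$, and with $B$ weighted as before. All the graph counts required are counts of subgraphs of $K_{r,\ell}$, since $j+1+(r-s)\leq r$ and $j+1+h\leq\ell$. The norm condition in the second application follows from H\"older's inequality, because $|D|^{5/2}\lesssim\Lambda^5$ and both $\Lambda$ and $\int g_b(z)g_b(x_I)\,db$ have $L^6$ norm $\lesssim1$. This proves the claim. Since $N_{s-j}\leq\int|D|f^h\lesssim1$, H\"older's inequality now gives $N_{s-j-1}\ll1$.

Let $F_\kappa$ be the part of $F$ coming from the tuples with $d(\bb)\leq n^\kappa$, and let
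\[
D'=\big(F_\kappa-(\Pi^{(i)}_\kappa f_\Psi)^h\big)^\flat.
\]
By (H2), (H3) and Lemma \ref{stable}, $\|D-D'\|_1\ll1$. Also $|D'|\lesssim\Lambda^h$, so $\|D-D'\|_2\ll1$ by (F2). When all the other variables are fixed, $\prod_{J\neq I}v_J$ is a cylinder function of $x_I$, by the maximality of $I$. In $\langle D,D'\rangle$, the variable $x_i$ contributes a factor $\lesssim n^{6\kappa}$ by \eqref{sup}, and each other variable indexed by $[s]\setminus I$ contributes a factor $d(\bb)$. Hence $|\langle D,D'\rangle|\lesssim n^{6\kappa}N_{s-j-1}$. Taking $\kappa$ small, we obtain $\|D\|_2\ll1$.
\end{proof}

\subsection{Finding several common neighbours}

To deal with repeated edges we shall pass to the neighbourhood of a vertex. We first check that (H3) survives. Let $c_3(b,b',b'')=\int g_bg_{b'}g_{b''}\,dx$.

\begin{lemma}\label{inherit}
Let $g$ be an $\ell$-host and let $K\lesssim1$. There is $\delta'\in(0,1/r)$ such that, for every $\kappa>0$,
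\[
\int c_3^r\;\one(c(b,b')\leq K)\;\one(n^\kappa<c_3\leq n^{\delta'})\ll1.
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa\leq\tau$. Put $\Pi'=\Pi-\Pi_{\kappa/4}$. Write $c_3=\gamma_0+\gamma_1+\gamma_2$ according to the decomposition $g_{b''}=\Pi_{\kappa/4}g_{b''}+\Pi'g_{b''}+\bar g_{b''}$. On the region of integration $|\gamma_0|\lesssim n^{3\kappa/4}$, so $c_3\leq3\max(|\gamma_1|,|\gamma_2|)$ there. By Lemma \ref{stable},
\[
\int c_3^{r-2}\gamma_1^2=\langle f^2,\Pi'^{(1)}\Pi'^{(2)}f\rangle\leq\|f\|_4^2\,\|\Pi'^{(1)}f\|_2\ll1.
\]
Also $\int\gamma_2^2=\int\nu^2(\bar g\bar g^*)\leq\|\nu\|_4^2\|c-L\|_2\leq n^{-\varepsilon}$ for some $\varepsilon<1$ independent of $\kappa$. The integral in the lemma is at most $9\int c_3^{r-2}\gamma_1^2+9n^{(r-2)\delta'-\varepsilon}$, so we may take $\delta'=\varepsilon/r$.
\end{proof}

Let $f^{[m]}$ be the integral of $(g_{b_1}\cdots g_{b_m})^{\otimes r}$ over all $m$-tuples of \emph{distinct} points of $B$.

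\begin{lemma}\label{multiple}
Let $g$ be an $\ell$-host with $\ell\geq s+m$, and let $T\geq0$ be an $s$-test. If $\langle T,f\rangle\gtrsim1$, then $\langle T,f^{[m]}\rangle\gtrsim1$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Let $m\geq2$. By Lemma \ref{count}(a), $\langle T,W\rangle\gtrsim1$. Hence $\langle T,W^2\rangle\gtrsim1$, and Lemma \ref{count}(b) gives $\langle T,f'\rangle\gtrsim1$. The pairs with $b=b'$ contribute at most $n^{r\delta-1}$ to this quantity. By (H3), the pairs with $c>n^\kappa$ contribute negligibly for every $\kappa$. So there is $K\lesssim1$ such that the pairs with $b\neq b'$ and $c(b,b')\leq K$ contribute $\gtrsim1$.

For each $b$, let $A_b$ be $A$ weighted by $g_b$, and define a kernel on $A_b\times B$ by
\[
g^b(x,b')=g(x,b')\,\one\big(b'\neq b,\ c(b,b')\leq K\big).
\]
Let $\alpha(b)$ be the quantity $\langle T,f\rangle$ computed for this kernel and this space. Then $\alpha\leq K^r$ and $\int\alpha\gtrsim1$. Moreover, $\int\hom_{r,\ell-1}(g^b)\,db\leq\hom_{r,\ell}(g)$. By (F3), there is a set of $b$ of measure $\gtrsim1$ on which $\alpha(b)\gtrsim1$ and $g^b$ is $(r,\ell-1)$-tame.

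Each value of the codegree kernel of $g^b$ on $B\times B$ is either $c_3(b,b',b'')$ or $0$. By Lemma \ref{inherit} and Markov's inequality, for each fixed $\kappa$ the estimate in (H3) holds for $g^b$, with $\delta'$, outside a negligible set of $b$. Discard these sets for $\kappa=1,1/2,\dots,1/i(n)$, where $i(n)\to\infty$ slowly enough that a set of measure $\gtrsim1$ remains. For the remaining $b$, the kernel $g^b$ satisfies (H3). Trimming it gives an $(\ell-1)$-host. We keep $\alpha(b)\gtrsim1$ when we trim, because the function $f$ of this kernel has $L^2$ norm $\lesssim1$ and its columns have $L^1$ norm at most $K$. Apply the induction hypothesis to these hosts and integrate over $b$.
\end{proof}

\subsection{The embedding}

Suppose, for a contradiction, that the graphs $G$ in Theorem \ref{reduced} exist. Let $A=B=V(G)$, with the uniform probability measure, and let $k=2|V(H)|$. Call an $r$-set of vertices \emph{heavy} if it has at least $k$ common neighbours, and \emph{light} otherwise. Every $k$-set of vertices contains a light $r$-set, since otherwise we could embed $H$ greedily.

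\begin{lemma}\label{clean}
Along a subsequence, there are an $r$-host $g$, supported on the edges of $G$, and a number $K\lesssim1$ such that $\int g\gtrsim1$ and $\|(c-K)_+\|_2\ll1$.
\end{lemma}

\begin{proof}
Let $g_0$ be $n^{1/r}$ times the adjacency matrix of $G$. Then
\[
\hom_{r,r}(g_0)=n^{-r}\sum_{b_1,\dots,b_r}|N(b_1)\cap\dots\cap N(b_r)|^r.
\]
In any set of size at least $k$, a proportion at least $1/\binom kr$ of the $r$-subsets are light. Each light set lies in at most $k^r$ of the common neighbourhoods in the sum. So the sum is $O(n^r)$, and every kernel $0\leq g\leq g_0$ is $(r,r)$-tame.

Put $d=n^{1-1/r}$. Let $\mathcal F_i$ be the set of tuples $(x,b_1,\dots,b_i)$ in which $b_1,\dots,b_i$ are distinct neighbours of $x$, any $r$ of which form a heavy set. Then $|\mathcal F_{r-1}|\gtrsim nd^{r-1}$ and $\mathcal F_k=\emptyset$. So, along a subsequence, there is $i\geq r-1$ with
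\[
|\mathcal F_i|\gtrsim nd^i\qquad\text{and}\qquad|\mathcal F_{i+1}|/(nd^{i+1})\ll1.
\]
For each $x$, independently, choose $z(x)\in N(x)^{i-1}$ uniformly at random. Let $g(x,b)=n^{1/r}$ if $(x,z(x),b)\in\mathcal F_i$, and let $g(x,b)=0$ otherwise. Then $\mathbb E\int g\gtrsim1$. Since $\int g_0\lesssim1$, we have $\int g\gtrsim1$ with probability $\gtrsim1$.

For $b\neq b'$,
\[
\mathbb E\,c(b,b')\lesssim n^{2/r-1}d^{1-i}\,\big|\{(x,z):(x,z,b),(x,z,b')\in\mathcal F_i\}\big|.
\]
The pairs $(x,z)$ with $(x,z,b,b')\in\mathcal F_{i+1}$ contribute $|\mathcal F_{i+1}|/(nd^{i+1})$ to the integral of the right-hand side over $b,b'$. For every other pair $(x,z)$, some $r-2$ entries of $z$ form a light set together with $b$ and $b'$. Choosing these entries first, then $x$, and then the rest of $z$, we see that there are $\lesssim n^{r-2}d^{i-r+1}$ such pairs. They contribute $\lesssim1$ for every $b,b'$. The diagonal $b=b'$ contributes $\lesssim n^{1/r-1}$ to $\int c$. Hence $\|(\mathbb Ec-K)_+\|_1\ll1$ for some $K\lesssim1$.

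The variance of $c(b,b')$ is at most $n^{2/r-1}\mathbb E\,c(b,b')$, so also $\mathbb E\|(c-K)_+\|_1\ll1$. Fix an outcome with $\int g\gtrsim1$ and $\|(c-K)_+\|_1\ll1$. The latter bound gives (H3) for small $\delta$, and $\|(c-K)_+\|_2\ll1$ by (F2). All rows and columns of $g_0$ have $L^1$ norm $\lesssim1$. So trimming gives (H2) and preserves the other properties.
\end{proof}

Fix this host $g$. The next lemma provides a hypergraph $\mathcal W$ with many cliques, whose edges can be exchanged one at a time for tuples with a common neighbour.

\begin{lemma}\label{model}
There is a set $\mathcal W\subset A^r$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The set of $x\in A^k$ such that $(x_{i_1},\dots,x_{i_r})\in\mathcal W$ for all distinct $i_1,\dots,i_r$ has measure $\gtrsim1$.
\item If $4\leq s<r$ and $T\geq0$ is an $s$-test with $\int_{\mathcal W}T\gtrsim1$, then $\langle T,f\rangle\gtrsim1$.
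\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\tau$ so small that $n^{4k\tau}\|(c-K)_+\|_2^2\leq1$. For even $p$ with $2\leq p\leq2k$, (F1) gives
\[
\int L^p\leq\int L^{p-2}c^2\leq2K^2\int L^{p-2}+2\|L\|_\infty^{p-2}\|(c-K)_+\|_2^2.
\]
By \eqref{sup} and induction, $\|L\|_{2k}\lesssim1$. Define
\[
\pi(x_1,\dots,x_k)=\int\prod_{i\leq k}\tilde g_b(x_i)\,db.
\]
Then $\|\pi\|_2^2=\int L^k\lesssim1$. Since $k$ is even, $\int\pi\geq(\int\tilde g)^k\geq(\int g-n^{-\tau})^k\gtrsim1$. Moreover, replacing any of the factors $\tilde g_b$ by $\Pi_\kappa g_b$ changes $\pi$ negligibly in $L^2$. Indeed, by (F1), the square of the change made by each replacement is at most $\int(L-L_\kappa)L^{k-1}\lesssim\|L-L_\kappa\|_2$.

Let $\mathcal W$ consist of those $x\in A^r$ for which
\[
\int_{A^{k-r}}|\pi(x,w)|\,dw\geq\frac{\|\pi\|_1}{2k^r}.
\]
As $\pi$ is symmetric, the set in (a) carries at least half of $\|\pi\|_1$. By Cauchy--Schwarz its measure is $\gtrsim1$.

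Let $T$ be as in (b). Then $\int T(x)|\pi(x,w)|\gtrsim1$, so $\int T\pi^2\gtrsim1$. Obtain $\pi'$ from $\pi$ by replacing all $k$ factors by $\Pi_\kappa g_b$, and obtain $\pi''$ by replacing only the last $k-r$. Then $\int T\pi'\pi''\gtrsim1$. Fix suitable values of $w$ and of the variable $b$ in the definition of $\pi'$. Using \eqref{sup} to normalise, we obtain an $s$-test $T'$ with $|T'|\leq T$ and a function $\Psi:B\to[-1,1]$ such that $|\langle T',W_\Psi\rangle|\gtrsim n^{-6k\kappa}$. The error in Lemma \ref{count}(a) is negligible uniformly in $T'$ and $\Psi$. Hence
\[
\langle T,f\rangle\geq|\langle T',f_\Psi\rangle|\gtrsim n^{-6k\kappa}
\]
for every sufficiently small $\kappa$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduced}]
Identify $X$ with a subset of $[k]$. Let $e_1,\dots,e_N$ be the distinct edges of the hypergraph, with multiplicities $m_i$ and private sets $S_i$. Order each $e_i$ so that $S_i$ comes first. For $0\leq i\leq N$, let $\mathcal X_i$ be the set of those $x\in A^k$ such that
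\begin{itemize}
\item $x_{e_p}$ has at least $m_p$ common neighbours in $G$ for each $p\leq i$;
\item $x_{e_p}\in\mathcal W$ for each $p>i$.
\end{itemize}
We show by induction that $\mathcal X_i$ has measure $\gtrsim1$. For $i=0$ this is Lemma \ref{model}(a).

Let $i\geq1$. Fix the values $w$ of the coordinates outside $e_i$, and let $T_w(x_{e_i})$ be the indicator function of the above conditions for all $p\neq i$. None of these edges $e_p$ contains $S_i$, so $T_w$ is an $|S_i|$-test. Since $\mathcal X_{i-1}$ has measure $\gtrsim1$, there is a set of $w$ of measure $\gtrsim1$ for which $\int_{\mathcal W}T_w\gtrsim1$. For these $w$, Lemma \ref{model}(b) gives $\langle T_w,f\rangle\gtrsim1$. As $|S_i|+m_i\leq r$, Lemma \ref{multiple} then gives $\langle T_w,f^{[m_i]}\rangle\gtrsim1$. We have $\|f^{[m_i]}\|_{r/m_i}\leq\|f\|_r^{m_i}\lesssim1$ and $r/m_i>1$. So the set where $T_w=1$ and $f^{[m_i]}>0$ has measure $\gtrsim1$. Every tuple in this set has $m_i$ distinct common neighbours, which completes the induction.

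The tuples $x\in A^k$ with two equal entries have measure $O(1/n)$. Those in which some $r+1$ entries have a common neighbour have measure $\lesssim n\cdot n^{-(r+1)/r}=n^{-1/r}$. So for large $n$ there is a tuple $x\in\mathcal X_N$ of neither kind. Map $X$ into $G$ according to $x$, and choose $m_i$ common neighbours of each $x_{e_i}$. The vertices chosen for different $i$ are different, because the union of two distinct edges has at least $r+1$ elements.

It remains to ensure that no chosen neighbour is itself an entry of $x$. The tuples with two adjacent entries also have measure $\lesssim n^{-1/r}$, so we may exclude them when choosing $x$. We then obtain a copy of $H$ in $G$, a contradiction.
\end{proof}

\end{document}
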